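\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\newcommand{\pgw}{\mathrm{PGW}}
\newcommand{\avg}{\sideset{}{^*}\sum}

\title[Local algorithms and hypergraph matchings]
{Local algorithms for hypergraph matchings have exponent $1/(k-2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for $k\ge3$ every factor of i.i.d.\ matching of the $d$-regular
$k$-uniform hypertree misses at least a $d^{-1/(k-2)}(\log\log d)^{-O(1)}$
fraction of the vertices. The exponent is sharp: a simple swapping algorithm
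misses only an $O(d^{-1/(k-2)})$ fraction.

This locates the limit of local methods, such as the R\"odl nibble, on random
regular hypergraphs. The random greedy algorithm has exponent $1/(k-1)$, while
for large $d$ these hypergraphs contain perfect matchings.

The same bounds hold for Poisson hypertrees. They give obstructions to local
algorithms in Shamir's problem and in the random axial assignment problem.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The standard way to build a nearly perfect matching in a regular hypergraph is
to make random choices at all vertices in parallel, resolve the conflicts, and
repeat. This is the R\"odl nibble \cite{Rodl}. Many refinements aim to reduce
the fraction of vertices that it leaves uncovered. In this paper we ask how
small that fraction can be made by any procedure of this kind. For $k$-uniform
hypergraphs of degree $d$ that look locally like trees, the answer turns out to
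be $d^{-1/(k-2)}$, up to a power of $\log\log d$.

By a local algorithm we mean a rule that puts i.i.d.\ labels on the hypergraph
and decides whether to select an edge by looking at a labelled neighbourhood of
that edge. The radius of the neighbourhood may depend on $k$ and $d$ in any
way, and the rule need not be computationally efficient. The output is called a
\textbf{factor of i.i.d.}\ matching. Section~\ref{sec:regular} has the precise
definition.

For graphs there is no obstruction. Lyons and Nazarov \cite{LN} constructed a
factor of i.i.d.\ perfect matching of the $d$-regular tree for $d\ge3$, so local
algorithms can leave an arbitrarily small fraction of vertices uncovered.

For $k\ge3$, Alon, Kim and Spencer \cite{AKS} showed that the nibble leaves a
$d^{-1/(k-1)+o(1)}$ fraction of a regular linear hypergraph uncovered, and they
asked whether this is tight. The same exponent governs the random greedy
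algorithm (see \cite{BB,Kee}) and the measurable matchings of Thornton
\cite{Tho}. Kang, K\"uhn, Methuku and Osthus \cite{KKMO} passed it for $k\ge4$,
when $d$ is large compared with the number of vertices. They followed the nibble
with local augmentations and raised the exponent by an amount of order $k^{-3}$.
They also noted that their method can be iterated. For $k=3$, Frieze and Sorkin
\cite{FS} used deeper augmenting trees in the random assignment model, and
exponents tending to $1$ are implicit in their analysis.

In random hypergraphs the optimum is far better than any of these bounds.
Cooper, Frieze, Molloy and Reed \cite{CFMR} proved that a random $d$-regular
$k$-uniform hypergraph on $n\in k\mathbb N$ vertices has a perfect matching with
high probability once $d$ is a large constant. Johansson, Kahn and Vu \cite{JKV}
solved Shamir's problem by showing that average degree of order $\log n$
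suffices in the Erd\H{o}s--R\'enyi model. Neither proof gives an algorithm. It
is natural to ask whether deeper and deeper augmentations close this gap, as
they do for graphs. We are not aware of an earlier quantitative lower bound that
applies to all local algorithms.

We show that the gap cannot be closed. Every local algorithm leaves at least a
$d^{-1/(k-2)}(\log\log d)^{-O(1)}$ fraction of the vertices uncovered. In
particular, no regular hypertree with $k\ge3$ and $d\ge2$ has a factor of
i.i.d.\ perfect matching, even approximately. We also give a local algorithm
that leaves an $O(d^{-1/(k-2)})$ fraction uncovered.

The lower bound is our main result. It rests on the idea with which Rahman and
Vir\'ag \cite{RV} sharpened the theorem of Gamarnik and Sudan \cite{GS} on
independent sets. One runs many copies of the algorithm, resampling the labels
on a common random set. The copies obey an entropy inequality, which can be
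written in terms of a conditional probability called the stability. One then
tunes the density of the resampled set until the inequality fails. This idea has
since been developed for other classes of algorithms and other problems, for
example in \cite{Wein,BH}.

We also treat Poisson hypertrees, which are the local limits of sparse
Erd\H{o}s--R\'enyi hypergraphs. At the threshold in Shamir's problem we find that
local algorithms leave at least $n(\log n)^{-1/(k-2)-o(1)}$ vertices uncovered.
Frieze and Sorkin \cite{FS} asked for asymptotically optimal polynomial time
algorithms for the random axial assignment problem in dimension $k\ge3$, for
which Martin, M\'ezard and Rivoire \cite{MMR} predict a frozen phase. We show
that local algorithms cannot come within a constant factor of the optimum in any
such dimension.

The main difficulty is that tuning controls only the average of the stability.
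Resampling may disturb every vertex slightly, or a few vertices completely, or
act on many scales at once. The two extremes are ruled out for different
reasons, and we must interpolate between them. In addition, the uncovered
vertices carry entropy of their own. We offset most of it by working with a
nearly optimal algorithm.

\subsection{Organization of the paper}

Section~\ref{sec:regular} defines local algorithms and states the main result,
Theorem~\ref{thm:regular}. Section~\ref{sec:key} sets up the coupling and states
the key inequalities, Theorem~\ref{thm:key}. The lower bound is deduced from them
in Section~\ref{sec:proof}, and they are proved in Section~\ref{sec:entropy}.
Section~\ref{sec:poisson} contains the result for Poisson hypertrees, the
algorithm that gives the upper bound in both models, and the applications.

\section{Local algorithms for matchings in regular hypergraphs}\label{sec:regular}

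Throughout, $k\ge3$ is fixed, all hypergraphs are $k$-uniform, and constants may
depend on $k$. A \textbf{site} of a hypergraph is a vertex or an edge. The sites
are the nodes of the incidence graph, and distances and girth refer to this
graph. A hypergraph is a \textbf{hypertree} if its incidence graph is a tree.
Let $\T_d$ be the rooted hypertree in which every vertex lies in $d$ edges.

Give the sites independent labels, uniform on $[0,1]$. We split a label into
several independent random variables whenever convenient. A \textbf{local
algorithm} of radius $r$ is a measurable rule that selects a set $M$ of edges.
Whether $e\in M$ must depend only on the isomorphism class of the labelled
$r$-neighbourhood of $e$, and $M$ must almost surely be a matching. Define
\[
\eps_k(d)=\inf\,\pr[\text{the root of $\T_d$ is not covered by $M$}],
\]
where the infimum is over local algorithms of all finite radii. Allowing rules
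of infinite radius does not change $\eps_k(d)$. Indeed, such a rule can be
approximated in probability by one of finite radius, after which we discard any
selected edge that meets another.

\paragraph{\textbf{Example: the random greedy matching}}
Regard the edge labels as times, and insert an edge at its time if all its
vertices are still uncovered. Delete all edges at the root but one, and let
$\theta(s)$ be the probability that the root is uncovered at time $s$.
Independence of the branches gives $\theta'=-\theta^b$ with $b=(k-1)(d-1)$. So
the root of $\T_d$ stays uncovered with probability
$\theta(1)^d=b^{-d/(b-1)}\sim((k-1)d)^{-1/(k-1)}$.

\paragraph{\textbf{From hypertrees to finite hypergraphs}}
A local algorithm of radius $r$ on $\T_d$ can be run on a finite $d$-regular
hypergraph, provided that we reject the edges whose $(r+2)$-neighbourhood
contains a cycle. If short cycles are rare, the expected fraction of uncovered
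vertices is close to its value on $\T_d$. Thus $\eps_k(d)$ is the best asymptotic
performance of local algorithms on regular hypergraphs of large girth and on
random regular hypergraphs.

\begin{thm}\label{thm:regular}
For every $k\ge3$ there are constants $c,C>0$ such that for all $d\ge2$,
\[
\frac{c\,d^{-1/(k-2)}}{(\log\log 8d)^{k+2}}\;\le\;\eps_k(d)\;\le\;C\,d^{-1/(k-2)}.
\]
\end{thm}

The upper bound is proved in Section~\ref{sec:swap}. We turn to the lower bound.

\subsection{Key inequalities for the stability of local matchings}\label{sec:key}

We work in a slightly more general model, which will also cover Poisson
hypertrees. Fix an integer $D\ge2$ and $p\in(0,1]$, and put $d=Dp$. Each edge of
$\T_D$ is independently \textbf{open} with probability $p$, and closed otherwise.
The \textbf{mark} of a site is its label together with, for an edge, its state.
An algorithm may read all marks within a bounded distance, but it may select only
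open edges. Let $\eps(D,p)$ be the corresponding infimum. Then
$\eps_k(d)=\eps(d,1)$, and the reader may take $p=1$ at first.

Fix such an algorithm. Let $r$ be its radius and $\eps$ the probability that it
leaves the root uncovered. We run it on a finite $D$-regular hypergraph $G$ with
$n$ vertices and girth larger than $2r+20$. Such a $G$ exists because there are
biregular bipartite graphs of arbitrarily large girth. A starred sum over the
vertices or edges of $G$ denotes an expected sum per vertex:
\[
\avg_v F_v=\frac1n\,\E\sum_v F_v,\qquad \avg_e F_e=\frac1n\,\E\sum_e F_e .
\]

Now we couple copies of the output $M$. Given $t\in[0,1]$, declare each site
\textbf{hidden} independently with probability $t$. Let $\F$ be the
$\sigma$-algebra generated by the hidden set and the marks of the other sites.
Resampling the hidden marks again and again gives matchings $M^1,M^2,\dots$,
which are i.i.d.\ given $\F$. The \textbf{stability} of an edge $e$ is
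\[
x_e=\pr[e\in M\mid\F].
\]
It is the limiting fraction of copies that contain $e$. Also put
\[
z_v=\pr[v\text{ is uncovered}\mid\F],\qquad \omega_e=\pr[e\text{ is open}\mid\F].
\]
Then $x_e\le\omega_e\in\{0,p,1\}$, $\avg_v z_v=\eps$, and
\begin{equation}\label{eq:fractional}
z_v+\sum_{e\ni v}x_e=1\quad\text{for every }v.
\end{equation}

On $[0,1]$ define
\[
\eta(x)=-x\log x,\qquad g(x)=\eta(1-x),\qquad h=\eta+g,\qquad q(x)=x(1-x).
\]
Note that $q(x)\le g(x)\le x$. Write
\[
q_e=q(x_e),\qquad G_v=\sum_{e\ni v}g(x_e),\qquad \psi_e=\omega_e\,h(x_e/\omega_e),
\]
with $\psi_e=0$ if $\omega_e=0$. A random function on the vertices is
\textbf{local} if one isomorphism invariant rule computes its value at each $v$
from the marks and the hidden set within distance $r+1$ of $v$. A vertex set is
local if its indicator is. Its \textbf{density} is the probability that it
contains a given vertex.

\begin{thm}\label{thm:key}
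The following hold for every $t\in[0,1]$.
\begin{enumerate}
\item[(a)] The stability satisfies
\[
\avg_v G_v\le\avg_e\psi_e+\avg_v\eta(z_v).
\]
\item[(b)] If $A$ is a local set of density $a$, then for every $\lambda>0$,
\[
\avg_{e\ \mathrm{open}}\one\{e\subset A\}\le\frac{h(a)+d\,a^k\exp(\lambda)}{\lambda}.
\]
\item[(c)] Let $y$ be a local function with values in $[0,1]$ and mean at most
$a\le1/2$. Let $y_{e,1}\ge\dots\ge y_{e,k}$ be its values on the edge $e$. Then
for every $\beta>0$,
\[
\avg_{e\ \mathrm{open}}\min\{y_{e,1}\cdots y_{e,k-1},\ \beta y_{e,k-1}\}
\le 2^k d\,a^{k-1}+4\beta h(a).
\]
\end{enumerate}
\end{thm}

Part (b) remains true if all edges are counted and $d$ is replaced by $D$. To see
this, apply it with $p=1$ and regard the original states as part of the labels.

\paragraph{\textbf{Relation to the approach of Rahman and Vir\'ag}}
This paragraph is only motivation. In \cite{RV} a first moment count on a random
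regular graph gives one inequality for each number of copies, and that number is
then sent to infinity. Part (a) plays the role of the limiting inequality. For
$p=1$ it says that the Bethe entropy of the fractional matching $x$ is
nonnegative.

To see where the exponent comes from, let $p=1$ and suppose that no vertex is
uncovered. Suppose also that each vertex has one edge of stability $1-\delta$,
and that the remaining mass is spread evenly over its other edges. The right side
of (a) minus the left side is then
\[
\frac\delta k\big(\log(d\,\delta^{k-2})+O(1)\big).
\]
This is negative when $\delta\ll d^{-1/(k-2)}$. The first moment count for two
copies has $d^2$ in place of $d$, since the edges of both copies may be chosen
freely. With many copies, the freedom to choose the common part is shared among
all of them and becomes negligible.

\subsection{Proof of the lower bound from Theorem \ref{thm:key}}\label{sec:proof}

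We prove the following statement. The lower bound in Theorem~\ref{thm:regular}
is the case $p=1$ and $\delta=c\,d^{-1/(k-2)}$.

\begin{prop}\label{prop:main}
There is a constant $c\in(0,1/16)$ with the following property. Suppose that
$0<\delta\le c$, that $d\,\delta^{k-2}\le c$, and that either $p=1$ or
$p\le\delta$. Then
\[
\eps(D,p)\ge\frac{c\,\delta}{(\log\log(1/\delta))^{k+2}}.
\]
\end{prop}

In this section $\delta$ is small and $d\delta^{k-2}\le1$. The notation
$o(\cdot)$ refers to $\delta\to0$, uniformly in $D$, $p$ and the algorithm. Put
\[
L=\log(1/\delta),\qquad \Lambda=(\log L)^{k+2}.
\]
Choose an algorithm with $\eps\le\eps(D,p)+\delta^2$. We may assume that
$\eps<\delta$, since otherwise there is nothing to prove.

\paragraph{\textbf{Tuning the coupling}}
The density of vertices not covered by $M^1\cap M^2$ is
\[
\Delta(t)=\avg_v\Big(1-\sum_{e\ni v}x_e^2\Big)=\eps+k\avg_e q_e,
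\]
where we used \eqref{eq:fractional}. Conditioning on the hidden set shows that
$\Delta$ is a polynomial in $t$. At $t=0$ every $x_e$ is $0$ or $1$, so
$\Delta(0)=\eps$. At $t=1$ every $x_e$ equals $(1-\eps)/D$, so
$\Delta(1)\ge1/2$. We fix $t$ with $\Delta(t)=\delta$. Then
\begin{equation}\label{eq:tuned}
\avg_e q_e=\frac{\delta-\eps}{k}.
\end{equation}

Call an edge \textbf{major} if $x_e>1/2$, and \textbf{minor} if $0<x_e\le1/2$.
Major edges are pairwise disjoint. They have $\omega_e=1$, because $p=1$ or
$p\le1/2$. The letter $f$ always denotes a major edge, and sums over $f$ run over
the major edges. Put $y_f=1-x_f$. Define $y_v=y_f$ if $v$ lies in the major edge
$f$, and $y_v=1$ if $v$ lies in no major edge. In both cases
$y_v\le2(1-\sum_{e\ni v}x_e^2)$. Together with \eqref{eq:fractional} and
\eqref{eq:tuned}, this gives
\begin{equation}\label{eq:mass}
y_v=z_v+\sum_{e\ni v\text{ minor}}x_e,\qquad
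\avg_v y_v\le2\delta,\qquad \avg_{e\text{ minor}}x_e\le\delta.
\end{equation}

The \textbf{depth} of a vertex is $u_v=\log(1/y_v)\in[0,\infty]$. The depth of an
edge is $u_e=\max_{v\in e}u_v$. Thus $u_f=\log(1/y_f)$, and minor edges have
finite depth. We use the convention $0\cdot\infty=0$. Split the depth at
$\Lambda$, and define a weight, by
\[
\hat u=\min(u,\Lambda),\qquad \check u=(u-\Lambda)_+,\qquad
\chi=(\hat u/\Lambda)^{1/k}.
\]
We write $\hat u_v$, $\check u_e$, $\chi_e$ and so on for the values at a site.
Note that $\chi_v\le\chi_e$ when $v\in e$, and that
$\chi u=\chi\hat u+\check u$.

We will split each term of Theorem~\ref{thm:key}(a) into a shallow part, of
weight $1-\chi$, and a deep part, of weight $\chi$. First we record the only
place where the near optimality of the algorithm is used.

\begin{lem}\label{lem:hall}
We have
\[
\avg_f y_f\check u_f\le\avg_{e\ \mathrm{minor}}x_e\check u_e+o(\delta).
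\]
\end{lem}

\begin{proof}
Fix $s>0$. Add to $M$ all major edges of depth greater than $s$, and delete the
other edges of $M$ that meet one of them. The result is a matching of open edges.
It is the output of a local algorithm of radius $r+2$, which generates the hidden
set from its labels. So its expected number of edges per vertex exceeds that of
$M$ by at most $\delta^2$. Almost surely every deleted edge is minor and has
depth greater than $s$. Taking conditional expectations given $\F$, we get
\[
\avg_f y_f\one\{u_f>s\}\le\avg_{e\text{ minor}}x_e\one\{u_e>s\}+\delta^2.
\]
Integrate over $s\in[\Lambda,2L]$. The error term contributes at most
$2L\delta^2$. The part of the left side that is lost by stopping at $2L$ is at
most $\delta^2$, because $\exp(-u)(u-2L)_+\le\exp(-2L)$.
\end{proof}

\paragraph{\textbf{The shallow part}}
There are so few shallow vertices that they span hardly more open edges than
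vertices. We combine this with a subadditivity estimate at each vertex.

\begin{lem}\label{lem:shallow}
We have
\[
\avg_e(1-\chi_e)\big(\psi_e+\tfrac12q_e\big)\le\avg_v(1-\chi_v)G_v+\eps+o(\delta).
\]
\end{lem}

\begin{proof}
Let $A_0=\{v:u_v<\Lambda\}$. By \eqref{eq:mass} and Markov's inequality, its
density is at most $a_0=2\delta\exp(\Lambda)$. Note that $a_0=\delta^{1-o(1)}$.
Let $A\subset A_0$ be a local set of density $a>0$. Apply
Theorem~\ref{thm:key}(b) with $\lambda=\log(1/a)-(k-2)\log(a_0/\delta)$. Then
$da^{k-1}\exp(\lambda)\le d\delta^{k-2}\le1$. Also
$\lambda=\log(1/a)-O(\Lambda)$ and $\log(1/a)\ge L-O(\Lambda)$. Hence
\begin{equation}\label{eq:sparse}
\avg_{e\text{ open}}\one\{e\subset A\}\le a\,\frac{\log(1/a)+2}{\lambda}
\le\big(1+O(\Lambda/L)\big)\,a .
\end{equation}

The function $\tilde g=g-q/2$ is nonnegative and vanishes at $0$. It is concave,
since $\tilde g''(x)=1-1/(1-x)$. It is therefore subadditive. So
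\eqref{eq:fractional} gives, for $v\in e$,
\[
h(x_e)-q_e=\tilde g(x_e)+\tilde g(1-x_e)\le z_v+\sum_{e'\ni v}\tilde g(x_{e'}).
\]
Define the local function
\[
P_v=(1-\chi_v)\Big(z_v+\sum_{e\ni v}\tilde g(x_e)\Big).
\]
We have just shown that $(1-\chi_e)(h(x_e)-q_e)\le\min_{v\in e}P_v$. The function
$P$ vanishes outside $A_0$. On $A_0$ we have
$P_v\le z_v+G_v\le y_v(u_v+1)$, by \eqref{eq:mass} and $g(x)\le x$. Hence
$\avg_v P_v\le2\delta(\Lambda+1)$.

Apply \eqref{eq:sparse} to the sets $\{v:P_v>s\}$ and integrate over $s>0$. Edges
with $\omega_e=1$ are open and have $\psi_e=h(x_e)$. As $\Lambda^2/L\to0$, we
obtain
\begin{align*}
\avg_{e:\,\omega_e=1}(1-\chi_e)(\psi_e-q_e)&\le\avg_v P_v+o(\delta)\\
&\le\eps+\avg_v(1-\chi_v)G_v-\frac k2\avg_e(1-\chi_e)q_e+o(\delta).
\end{align*}
The second step uses $1-\chi_v\ge1-\chi_e$ for each of the $k$ vertices of $e$.

Edges with $\omega_e=0$ have $\psi_e=0$. It remains to consider edges with
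$\omega_e=p<1$, in which case $p\le\delta$. These have $\psi_e\le p$, and they
have $\chi_e=1$ unless $e\subset A_0$. By Theorem~\ref{thm:key}(b) for all edges,
with $\lambda=1$, their contribution to $\avg_e(1-\chi_e)\psi_e$ is at most
\[
p\,\big(h(a_0)+3Da_0^k\big)\le\delta h(a_0)+3\delta^2(a_0/\delta)^k=o(\delta).
\]
The lemma follows because $k/2-1\ge1/2$.
\end{proof}

\paragraph{\textbf{The deep part}}
A deep major edge contributes negative entropy to Theorem~\ref{thm:key}(a). We
pass this on to the minor edges that can displace it, and then count the minor
edges with Theorem~\ref{thm:key}(c).

\begin{lem}\label{lem:deep}
We have
\[
\avg_e\chi_e\big(\psi_e+\tfrac12q_e\big)+\avg_v\eta(z_v)
\le\avg_v\chi_vG_v+O\big(\Lambda\eps+d\,\delta^{k-1}\big)+o(\delta).
\]
\end{lem}

\begin{proof}
Let $R$ be the left side minus $\avg_v\chi_vG_v$. Edges with $x_e=0$ contribute
nothing. In the rest of this proof $e$ denotes a minor edge, and $m_e=\chi_ex_e$.
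From $g(x)\le x$ we get
\[
\psi_e+\tfrac12q_e\le x_e\log\frac{\omega_e}{x_e}+2x_e,\qquad
\psi_f+\tfrac12q_f\le y_fu_f+2y_f .
\]
Since $g(x_f)=y_fu_f$, we have $\avg_v\chi_vG_v\ge k\avg_f\chi_fy_fu_f$. Since
$z\log(y/z)\le\Lambda z+y\exp(-\Lambda)$, we also have
\[
\eta(z_v)=z_vu_v+z_v\log\frac{y_v}{z_v}\le z_v\check u_v+2\Lambda z_v+y_v\exp(-\Lambda).
\]
Adding these estimates gives
\begin{equation}\label{eq:R}
R\le\avg_e m_e\Big(\log\frac{\omega_e}{x_e}+2\Big)+2R_1+R_2-R_3+2\Lambda\eps+o(\delta),
\end{equation}
where
\begin{gather*}
R_1=\avg_f\chi_fy_f,\qquad
R_2=\avg_v z_v\check u_v-(k-1)\avg_f y_f\check u_f,\\
R_3=(k-1)\avg_f\chi_fy_f\hat u_f .
\end{gather*}

We rewrite these three terms as sums over minor edges. Let $\varphi\ge0$ be a
function of the depth with $\varphi(0)=0$. A vertex in no major edge has depth
$0$, so the identity in \eqref{eq:mass} gives
\begin{equation}\label{eq:balance}
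k\avg_f y_f\varphi(u_f)=\avg_v z_v\varphi(u_v)+\avg_e x_e\sum_{v\in e}\varphi(u_v).
\end{equation}
The choice $\varphi=\chi$ shows that
\begin{equation}\label{eq:R1}
R_1\le\eps+\avg_e m_e.
\end{equation}
The choice $\varphi=\check u$, followed by Lemma~\ref{lem:hall} and the bound
$m_e\le x_e$, shows that
\begin{equation}\label{eq:R2}
R_2=\avg_f y_f\check u_f-\avg_e x_e\sum_{v\in e}\check u_v
\le-\avg_e m_e\Big(\sum_{v\in e}\check u_v-\check u_e\Big)+o(\delta).
\end{equation}
For $R_3$ we take $\varphi=\chi\hat u=\Lambda^{-1/k}\hat u^{1+1/k}$. This is a
convex function of $\hat u$. Comparing it with its tangent at $\hat u_e$ gives
\[
\chi_v\hat u_v\ge\chi_e\big(\hat u_e-(1+1/k)(\hat u_e-\hat u_v)\big)\quad\text{for }v\in e.
\]
Put $\Gamma_e=\sum_{v\in e}(\hat u_e-\hat u_v)\ge0$. Summing over $v\in e$,
\[
\frac{k-1}{k}\sum_{v\in e}\chi_v\hat u_v
\ge\chi_e\Big((k-1)\hat u_e-\big(1-k^{-2}\big)\Gamma_e\Big)
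=\chi_e\Big(\sum_{v\in e}\hat u_v-\hat u_e+\frac{\Gamma_e}{k^2}\Big).
\]
Hence \eqref{eq:balance} gives
\begin{equation}\label{eq:R3}
R_3\ge\avg_e m_e\Big(\sum_{v\in e}\hat u_v-\hat u_e+\frac{\Gamma_e}{k^2}\Big).
\end{equation}

Now substitute \eqref{eq:R1}, \eqref{eq:R2} and \eqref{eq:R3} into \eqref{eq:R}.
Since $\exp(u_e-\sum_{v\in e}u_v)=y_{e,1}\cdots y_{e,k-1}$, we find that
\begin{equation}\label{eq:Rw}
R\le\avg_e m_e\Big(\log\frac{\omega_ew_e}{x_e}+4\Big)+O(\Lambda\eps)+o(\delta),
\end{equation}
where
\[
w_e=y_{e,1}\cdots y_{e,k-1}\exp(-\Gamma_e/k^2).
\]

Let $v$ be a vertex of least depth in $e$. Then
$y_{e,1}\le\exp(-\hat u_v/k^2)$ and $\Gamma_e\ge\hat u_e-\hat u_v$. As $k\ge3$,
the factors $y_{e,1}$ and $y_{e,k-1}$ are different factors of $w_e$. Therefore
\[
w_e\le y_{e,k-1}\exp(-\hat u_e/k^2).
\]
Set $\beta=L^{-2}$ and $w'_e=\min(w_e,\beta y_{e,k-1})$. If
$\hat u_e\ge2k^2\log L$ then $w'_e=w_e$. Otherwise $w_e\le L^2w'_e$, and
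\[
\chi_e\log\frac{w_e}{w'_e}\le\Big(\frac{2k^2\log L}{\Lambda}\Big)^{1/k}\cdot2\log L
=O\big((\log L)^{-1/k}\big).
\]
Since $\avg_e x_e\le\delta$, replacing $w_e$ by $w'_e$ in \eqref{eq:Rw} costs
only $o(\delta)$.

Finally, $x(\log(b/x)+4)\le b\exp(3)$ for all $b,x>0$. So the sum in
\eqref{eq:Rw}, with $w'_e$ in place of $w_e$, is at most
$\exp(3)\avg_e\omega_ew'_e$. The numbers $w'_e$ are $\F$-measurable, so
Theorem~\ref{thm:key}(c) with $a=2\delta$ gives
\[
\avg_e\omega_ew'_e=\avg_{e\text{ open}}w'_e
\le2^kd(2\delta)^{k-1}+4L^{-2}h(2\delta)=O(d\delta^{k-1})+o(\delta).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Add Lemmas~\ref{lem:shallow} and~\ref{lem:deep}, and cancel the entropy terms by
Theorem~\ref{thm:key}(a). With \eqref{eq:tuned} this leaves
\[
\frac{\delta-\eps}{2k}=\frac12\avg_e q_e\le C\Lambda\eps+C\,d\delta^{k-2}\cdot\delta+o(\delta)
\]
for some constant $C$. If $\delta$ and $d\delta^{k-2}$ are small enough, the last
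two terms add up to at most $\delta/(4k)$. Hence $\eps\ge c'\delta/\Lambda$ for a
constant $c'>0$. The proposition follows because
$\eps(D,p)\ge\eps-\delta^2$.
\end{proof}

\section{Inequalities for the stability: proof of Theorem \ref{thm:key}}\label{sec:entropy}

All three parts come from one entropy inequality. It is a variant of the
edge--vertex inequalities for factors of i.i.d., which go back to Bowen
\cite{Bow} and were developed in \cite{RV,BS,BGH}. Proofs that avoid counting
were given by Cs\'oka, Harangi and Vir\'ag \cite{CHV}, and a conditional version
for successive neighbourhoods is used by Khoury and Schild \cite{KS}. We need a
version that also conditions on the state of an edge, so we give a proof.

\subsection{An entropy inequality on hypergraphs of large girth}

Let $(X_s)$ be independent random variables indexed by the sites of $G$. They
need not be identically distributed. For each incidence $v\in e$, let $Z_{v,e}$
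take finitely many values and be a function of the $X_s$ within distance $r+1$ of
$v$. For a site $s$, let $Z_s$ be the list of the variables $Z_{v,e}$ over the
incidences that involve $s$.

\begin{lem}\label{lem:entropy}
With $H$ denoting Shannon entropy,
\[
\sum_{(v,e):\,v\in e}H(Z_{v,e})\le\sum_s H(Z_s\mid X_s).
\]
\end{lem}

\begin{proof}
Order the sites. For a finite valued function $Z$ of the $X_s$, consider the
conditional mutual information $I_s(Z)=I(Z;X_s\mid X_{<s})$. The chain rule gives
$H(Z)=\sum_sI_s(Z)$. By independence, $I_s(Z)=0$ if $Z$ does not depend on $X_s$.
By data processing, $I_s(Z')\le I_s(Z)$ if $Z'$ is a function of $Z$.

Fix $s$. The incidences with $I_s(Z_{v,e})>0$ lie in the ball of radius $r+2$
around $s$ in the incidence graph, and this ball is a tree. Send each of them to
whichever of $v$ and $e$ is farther from $s$. This map is injective and never
takes the value $s$. Therefore
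\[
\sum_{(v,e)}I_s(Z_{v,e})\le\sum_{s'\ne s}I_s(Z_{s'}).
\]
Summing over $s$ gives
$\sum_{(v,e)}H(Z_{v,e})\le\sum_s\big(H(Z_s)-I_s(Z_s)\big)$. Since $X_s$ is
independent of $X_{<s}$, we have $I_s(Z_s)=I(Z_s,X_{<s};X_s)\ge I(Z_s;X_s)$. So
$H(Z_s)-I_s(Z_s)\le H(Z_s\mid X_s)$.
\end{proof}

\subsection{The entropy of the coupled matchings}

We prove part (a). Given $\F$, the marks are still independent, although some of
them are now constant. Apply Lemma~\ref{lem:entropy} under this conditional law,
with $X_s$ the mark of $s$ and $Z_{v,e}=\one\{e\in M\}$.

The left side is $k\sum_eh(x_e)$. For a vertex $v$, the list $Z_v$ records which
edge covers $v$, if any. So
\[
H(Z_v\mid X_v)\le H(Z_v)=\eta(z_v)+\sum_{e\ni v}\eta(x_e).
\]
For an edge $e$, the mark $X_e$ determines whether $e$ is open, and a closed edge
is never selected. So $H(Z_e\mid X_e)\le\omega_eh(x_e/\omega_e)=\psi_e$. Since
$h-\eta=g$, we obtain
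\[
k\sum_eg(x_e)\le\sum_e\psi_e+\sum_v\eta(z_v).
\]
The left side equals $\sum_vG_v$. Taking expectations proves (a).

\subsection{The number of edges spanned by a local function}

Let $\sigma$ be a local function with finitely many values, and let $\pi$ be the
law of $\sigma_v$. Write $\sigma_e$ for its $k$ values on $e$, in any fixed
order. We claim that for every symmetric function $W\ge0$ of $k$ values,
\begin{equation}\label{eq:DV}
\avg_{e\text{ open}}W(\sigma_e)\le H(\pi)+\frac dk\int\big(\exp(W)-1\big)\,d\pi^{\otimes k}.
\end{equation}

Apply Lemma~\ref{lem:entropy} with $Z_{v,e}=\sigma_v$. This time $X_s$ consists
of the mark of $s$ and the indicator that $s$ is hidden. The joint law of
$\sigma_e$ and the state of $e$ is the same for all edges. So after division by
$n$ the lemma gives
\[
\frac Dk\big(kH(\pi)-H(\sigma_e\mid\text{state of }e)\big)\le H(\pi).
\]
The bracket is the average, over the state of $e$, of the relative entropy of the
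conditional law of $\sigma_e$ with respect to $\pi^{\otimes k}$. Let $\nu$ be the
law of $\sigma_e$ given that $e$ is open. Dropping the term for closed edges, we
get $\frac dk\,\mathrm{KL}(\nu\,\|\,\pi^{\otimes k})\le H(\pi)$. The variational
formula for relative entropy gives
\[
\int W\,d\nu\le\mathrm{KL}(\nu\,\|\,\pi^{\otimes k})+\log\int\exp(W)\,d\pi^{\otimes k}.
\]
Multiply by $d/k$ and use $\log x\le x-1$. This proves \eqref{eq:DV}.

Part (b) is \eqref{eq:DV} with $\sigma=\one_A$ and
$W(\sigma_e)=\lambda\one\{e\subset A\}$.

For part (c), round each positive $y_v$ up to the nearest number
$\bar y_v=2^{-i}$ with $i\ge0$, and put $\bar y_v=0$ if $y_v=0$. Then
$\E\bar y_v\le2a$. Let $a_i=\pr[\bar y_v=2^{-i}]$. For $j\ge0$ define
\begin{gather*}
\sigma^j_v=\bar y_v\one\{\bar y_v\ge2^{-j}\},\\
W_j=\one\{\bar y_{e,k-1}=2^{-j}\}\,
\min\{2^j\beta^{-1}\bar y_{e,1}\cdots\bar y_{e,k-1},\,1\}.
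\end{gather*}
Then $W_j$ is a symmetric function of $\sigma^j_e$, and the summand in (c) is at
most $\sum_j\beta2^{-j}W_j$. Moreover $\exp(W_j)-1\le2W_j$, and the entropy of
$\sigma^j_v$ is at most $\sum_{i\le j}h(a_i)$.

Apply \eqref{eq:DV} to each $j$, multiply by $\beta2^{-j}$, and sum. By the
concavity of $h$, the entropy terms add up to at most
\[
4\beta\sum_{i\ge0}2^{-i-1}h(a_i)\le4\beta\,h\Big(\sum_{i\ge0}2^{-i-1}a_i\Big)\le4\beta h(a).
\]
The other terms add up to at most $2d/k$ times the expected product of the $k-1$
largest among $k$ independent copies of $\bar y_v$. There are $k$ choices for the
omitted copy, so this expectation is at most $k(2a)^{k-1}$. This proves (c) and
completes the proof of Theorem~\ref{thm:key}.\qed

\section{Local algorithms for matchings in Erd\H{o}s--R\'enyi hypergraphs}\label{sec:poisson}

Let $\mathcal H(n,d)$ be the hypergraph on $n$ vertices in which each $k$-set is
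an edge independently with probability $d/\binom{n-1}{k-1}$. Its local limit is
the \textbf{Poisson hypertree} $\pgw_d$. The root of $\pgw_d$ lies in a
Poisson$(d)$ number of edges. Each of these brings $k-1$ new vertices, which
reproduce independently in the same way. Define $\eps^{\mathrm P}_k(d)$ as we
defined $\eps_k(d)$, with $\pgw_d$ in place of $\T_d$. The algorithm may use the
shape of the neighbourhood as well as its labels.

\begin{thm}\label{thm:poisson}
For every $k\ge3$ there are constants $c,C>0$ such that for all real $d\ge2$,
\[
\frac{c\,d^{-1/(k-2)}}{(\log\log 8d)^{k+2}}\;\le\;\eps^{\mathrm P}_k(d)\;\le\;C\,d^{-1/(k-2)}.
\]
\end{thm}

\subsection{Lower bound on the uncovered density in Poisson hypertrees}

Fix a local algorithm on $\pgw_d$. Every finite rooted hypertree of bounded
radius occurs with positive probability as a neighbourhood of the root. So the
algorithm almost surely outputs a matching on any locally finite hypertree. Run
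it on the open edges of $\T_D$ with $p=d/D$. As $D\to\infty$, every fixed
neighbourhood of the root in its open cluster converges in total variation to
that in $\pgw_d$. Hence
\[
\eps^{\mathrm P}_k(d)\ge\limsup_{D\to\infty}\eps(D,d/D).
\]
Now apply Proposition~\ref{prop:main} with $\delta=c\,d^{-1/(k-2)}$. Its
hypothesis $p\le\delta$ holds for all large $D$.

\subsection{An upper bound from swaps}\label{sec:swap}

We prove the upper bounds in Theorems~\ref{thm:regular} and~\ref{thm:poisson}
together. Let $\T$ be $\T_d$ or $\pgw_d$. We may assume that $d$ is large.

The basic move is the one from which the augmenting trees of \cite{FS} and the
augmenting stars of \cite{KKMO} are built. An edge with exactly one covered
vertex is inserted, and the matching edge at that vertex is removed. This keeps
the size of the matching but uncovers new vertices, which have not yet examined
their own edges. When the uncovered density is $\rho$, an uncovered vertex has
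about $d\rho^{k-2}$ such moves.

Independently for each edge, choose a uniform \textbf{owner} among its vertices,
a uniform priority in $[0,1]$, and a colour. The colour is red or blue with
probability $1/4$ each, and grey otherwise. Whenever a vertex must choose between
edges, it takes the one of highest priority. The algorithm has two stages.

\begin{description}
\item[The greedy stage] Each vertex acts once, at an independent uniform time in
$[-1,0]$. If it owns a red edge whose vertices are all uncovered, it inserts such
an edge into the matching.

\item[The swapping stage] From time $0$ on, each vertex has an independent
Poisson clock of rate one. An uncovered vertex is \textbf{fresh} unless it has
been declared \textbf{stale}. When the clock of a fresh vertex rings, the vertex
\textbf{wakes} and examines the blue edges that it owns. If one of them has all
its vertices uncovered, it inserts such an edge. Otherwise, if one of them has
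$k-1$ uncovered vertices and one vertex covered by a red edge, it inserts such an
edge and removes that red edge. Otherwise it \textbf{fails} and becomes stale.
\end{description}

Blue edges are never removed. So each vertex wakes at most once, and it lies in
at most two edges that are ever inserted.

The process is well defined, and up to any fixed time $T$ it is a factor of
i.i.d. Indeed, an action reads and changes only sites within distance $4$. An
influence that reaches the root from distance $R$ therefore needs $m=\Omega(R)$
actions, in increasing order of time, at distinct vertices within bounded
distance of a path of length $R$. The expected number of such configurations is
at most $C(k,d)^R(T+1)^m/m!$, which tends to $0$. So the matching at time $T$ can
be approximated by local algorithms, and it suffices to analyze the process.

The \textbf{status} of a vertex is fresh, stale, red or blue, where the last two
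refer to the colour of the edge that covers it. Let $P_s$ be the law of the
status of the root at time $s$. Let $\mu_s$ be the same law when the process is
run on a branch of $\T$. By a branch we mean the component of a child of the root
after the edge joining them is deleted.

\begin{lem}\label{lem:cavity}
We have $\frac12P_s\le\mu_s\le2P_s$. Suppose that the root acts at time $s$ in
the greedy stage, or wakes at time $s$ in the swapping stage. Given the set of
edges that it examines, the statuses of the other vertices in these edges are
i.i.d.\ with law $\mu_s$.
\end{lem}

\begin{proof}
An edge has no effect on the process until it is inserted. The edges examined by
the root can be inserted only by the root. So up to time $s$ the branches behind
them evolve independently of each other and of the rest of the hypertree. This
gives the second claim.

In $\pgw_d$ we have $\mu_s=P_s$. In $\T_d$, fix an edge $e$ at the root. With
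probability $1/2$ it is grey, and then the status of the root has law $\mu_s$.
Hence $P_s\ge\mu_s/2$. Conversely, at most two edges at the root are ever
inserted. By symmetry, given the status of the root, $e$ has been inserted with
probability at most $2/d$. If it has not, deleting $e$ does not change that
status. Hence $\mu_s\ge(1-2/d)P_s$.
\end{proof}

Let $\rho(s)$ be the probability that the root is uncovered at time $s$. The
number of edges of a given colour, red or blue, that the root owns is binomial or
Poisson with mean $d/(4k)$. By the Chernoff bound it is at least $d/(8k)$, except
with probability $\exp(-d/(32k))$.

In the greedy stage $\rho$ is nonincreasing. A vertex that is uncovered at time
$0$ found no edge to insert when it acted. By Lemma~\ref{lem:cavity},
\[
\rho(0)\le\exp\Big(-\frac{d}{32k}\Big)+\exp\Big(-\frac d{8k}\Big(\frac{\rho(0)}2\Big)^{k-1}\Big).
\]
It follows that $\rho(0)\to0$ as $d\to\infty$.

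Let $K\ge1$ be a large constant, and put $\rho_*=(K/d)^{1/(k-2)}$. We show that
$\rho(s)\le\rho_*$ at some finite time. Assume that $\rho(0)>\rho_*$. For $s\ge0$
let $a(s)$ and $b(s)$ be the densities of fresh and stale vertices, so that
$\rho=a+b$ and $b(0)=0$. Let $w(s)=\int_0^sa$ be the density of vertices that
have woken. Let $S$ be the first time at which one of the inequalities
\[
\rho>\rho_*,\qquad b<\rho_*/2,\qquad w<1/(4k)
\]
fails. Before time $S$ we have $a\ge\rho_*/2$, so $S$ is finite.

The hypertree is unimodular, so by mass transport we can compute the derivatives
of these densities from the point of view of the waking vertex. Fix $s<S$. Each
waking removes at most one red edge. So the red density is at least
$1-\rho(0)-kw\ge1/2$, and $\mu_s(\text{red})\ge1/4$. A waking vertex owns fewer
than $d/(8k)$ blue edges with probability at most
$2\exp(-d/(32k))/\rho_*\le d^{-2}$. By Lemma~\ref{lem:cavity}, it fails with
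probability
\[
\phi\le d^{-2}+\exp(-c_1d\rho^{k-2})\le d^{-2}+\exp(-c_1K\rho/\rho_*)\le\frac{\rho_*}{40\rho}.
\]
Here $c_1>0$ depends only on $k$, and the last step holds when $K$ and $d$ are
large.

A vertex that does not fail covers at least $k-2\ge1$ other uncovered vertices.
Its choice does not distinguish between fresh and stale ones. So each of them is
stale with probability
$\mu_s(\text{stale})/\mu_s(\text{uncovered})\ge b/(4\rho)$. Therefore
\[
b'\le a\Big(\phi-(1-\phi)\frac b{4\rho}\Big)\le\frac a\rho\Big(\frac{\rho_*}{40}-\frac b5\Big).
\]
This shows that $b(S)\le\rho_*/8$.

Again by Lemma~\ref{lem:cavity}, a waking vertex finds an edge with all vertices
uncovered with probability at least $c_2\min(1,d\rho^{k-1})$, where $c_2>0$
depends only on $k$. Swaps and failures do not change $\rho$. Hence
$\rho'\le-c_2\,a\min(1,d\rho^{k-1})$, and
\[
w(S)\le\frac1{c_2}\int_{\rho_*}^{\rho(0)}\Big(1+\frac1{dx^{k-1}}\Big)dx
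\le\frac1{c_2}\Big(\rho(0)+\frac1K\Big)\le\frac1{8k}
\]
when $K$ and $d$ are large. So the inequality that fails at time $S$ is the first
one, and $\rho(S)=\rho_*$. This completes the proofs of
Theorems~\ref{thm:regular} and~\ref{thm:poisson}.\qed

\subsection{Shamir's problem and axial assignments}

The lower bound does not depend on the radius, so the degree and the radius may
grow with $n$.

\begin{cor}\label{cor:shamir}
Let $2\le d(n)\le(\log n)^{O(1)}$ and $r(n)=o(\log n/\log\log n)$. Any local
algorithm of radius $r(n)$ on $\mathcal H(n,d)$ leaves in expectation at least
$(1-o(1))\,\eps_k^{\mathrm P}(d)\,n$ vertices uncovered. When $d$ has order
$\log n$, this is $n(\log n)^{-1/(k-2)-o(1)}$.
\end{cor}

\begin{proof}
The $(r+2)$-neighbourhood of a vertex has expected size $n^{o(1)}$. So it has at
most $n^{1/4}$ sites, except with probability $n^{-1/4+o(1)}$. Breadth first
exploration therefore couples it with the neighbourhood of the root of $\pgw_d$,
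with failure probability $n^{-1/4+o(1)}$. By Theorem~\ref{thm:poisson} this is
$o(\eps^{\mathrm P}_k(d))$.
\end{proof}

In the \textbf{axial assignment problem} there are $k$ disjoint classes of $n$
vertices. Each of the $n^k$ edges with one vertex in every class has an
independent exponential cost of mean one. Frankston, Kahn, Narayanan and Park
\cite{FKNP} proved that the expected minimum cost of a perfect matching is
$\Theta(n^{-(k-2)})$. Define the weight of an edge to be $n^{k-1}$ times its
cost. A local algorithm for this problem fixes a cutoff $\lambda$ and a radius,
and runs on the edges of weight at most $\lambda$. It may read the weights and
the classes. We require only that it covers most of the vertices.

\begin{cor}\label{cor:axial}
Suppose that a local algorithm for the axial assignment problem leaves an
expected fraction at most $\gamma+o(1)$ of the vertices uncovered as
$n\to\infty$. Then
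\[
\liminf_{n\to\infty}n^{k-2}\,\E[\mathrm{cost}]\ge
\begin{cases}
(\log(1/\gamma))^{1-o(1)}&\text{if }k=3,\\
\gamma^{-(k-3)+o(1)}&\text{if }k\ge4,
\end{cases}
\]
where the $o(1)$ terms in the exponents tend to $0$ as $\gamma\to0$, uniformly
over algorithms.
\end{cor}

\begin{proof}
Fix $s\ge2$ and put $B=k^{k-1}/(k-1)!$. Assign the vertices of $\pgw_{Bs}$ to the
$k$ classes uniformly at random, and keep the edges that meet every class. Give
these edges uniform weights in $[0,s]$. The component of the root is now the
local limit of the edges of weight at most $s$. If $s<\lambda$, each vertex uses
its label to generate its edges with weights in $(s,\lambda]$, together with
everything behind them. Run the algorithm, and keep the selected edges of weight
at most $s$. This is a local algorithm on $\pgw_{Bs}$.

It follows that the selected edges of weight at most $s$ leave an expected
fraction at least $\eps_k^{\mathrm P}(Bs)-o(1)$ of the vertices uncovered. So the
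expected number of selected edges of weight greater than $s$ is at least
$(\eps_k^{\mathrm P}(Bs)-\gamma-o(1))\,n$. By Fatou's lemma,
\[
\liminf_{n\to\infty}n^{k-2}\,\E[\mathrm{cost}]\ge\int_2^\infty\big(\eps_k^{\mathrm P}(Bs)-\gamma\big)_+\,ds.
\]
By Theorem~\ref{thm:poisson}, the integrand is at least a constant times
$s^{-1/(k-2)}(\log\log(1/\gamma))^{-(k+2)}$ for all $s$ up to
$\gamma^{-(k-2)+o(1)}$. Integrating over this range gives the claim.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

Our bounds determine the exponent, but they differ by a factor of
$(\log\log d)^{k+2}$. The loss comes from the entropy of uncovered vertices of
depth less than $\Lambda$, which Lemma~\ref{lem:deep} bounds by $O(\Lambda\eps)$.
We expect that $\eps_k(d)$ has order exactly $d^{-1/(k-2)}$, but we have not
proved this. Does $d^{1/(k-2)}\eps_k(d)$ converge?

The lower bounds apply to local algorithms only. They do not rule out polynomial
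time algorithms for Shamir's problem or for axial assignments, and they say
nothing about the largest matching in a given hypergraph. They do show that any
proof of an exponent above $1/(k-2)$ in the problem of Alon, Kim and Spencer,
valid for hypergraphs of arbitrarily large girth, must use a nonlocal
construction. For independent sets, Wein \cite{Wein} extended the bound of
\cite{RV} to low degree polynomials. It would be interesting to know whether the
exponent $1/(k-2)$ extends in the same way.

\begin{thebibliography}{99}

\bibitem{AKS} N.~Alon, J.-H.~Kim and J.~Spencer, \emph{Nearly perfect matchings in
regular simple hypergraphs}, Israel J. Math. 100 (1997), 171--187.

\bibitem{BGH} \'A.~Backhausz, B.~Gerencs\'er and V.~Harangi, \emph{Entropy
inequalities for factors of IID}, Groups Geom. Dyn. 13 (2019), 389--414.

\bibitem{BS} \'A.~Backhausz and B.~Szegedy, \emph{On large-girth regular graphs and
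random processes on trees}, Random Structures Algorithms 53 (2018), 389--416.

\bibitem{BB} P.~Bennett and T.~Bohman, \emph{A natural barrier in random greedy
hypergraph matching}, Combin. Probab. Comput. 28 (2019), 816--825.

\bibitem{Bow} L.~Bowen, \emph{A measure-conjugacy invariant for free group actions},
Ann. of Math. 171 (2010), 1387--1400.

\bibitem{BH} G.~Bresler and B.~Huang, \emph{The algorithmic phase transition of
random $k$-SAT for low degree polynomials}, FOCS 2021, arXiv:2106.02129.

\bibitem{CFMR} C.~Cooper, A.~Frieze, M.~Molloy and B.~Reed, \emph{Perfect matchings
in random $r$-regular, $s$-uniform hypergraphs}, Combin. Probab. Comput. 5 (1996),
1--14.

\bibitem{CHV} E.~Cs\'oka, V.~Harangi and B.~Vir\'ag, \emph{Entropy and expansion},
Ann. Inst. Henri Poincar\'e Probab. Stat. 56 (2020), 2428--2444.

\bibitem{FKNP} K.~Frankston, J.~Kahn, B.~Narayanan and J.~Park, \emph{Thresholds
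versus fractional expectation-thresholds}, Ann. of Math. 194 (2021), 475--495.

\bibitem{FS} A.~Frieze and G.~B.~Sorkin, \emph{Efficient algorithms for
three-dimensional axial and planar random assignment problems}, Random Structures
Algorithms 46 (2015), 160--196. See also the earlier version arXiv:1004.4239, in
which the names ``axial'' and ``planar'' are interchanged.

\bibitem{GS} D.~Gamarnik and M.~Sudan, \emph{Limits of local algorithms over sparse
random graphs}, Ann. Probab. 45 (2017), 2353--2376.

\bibitem{JKV} A.~Johansson, J.~Kahn and V.~Vu, \emph{Factors in random graphs},
Random Structures Algorithms 33 (2008), 1--28.

\bibitem{KKMO} D.~Y.~Kang, D.~K\"uhn, A.~Methuku and D.~Osthus, \emph{New bounds on
the size of nearly perfect matchings in almost regular hypergraphs},
arXiv:2010.04183.

\bibitem{Kee} P.~Keevash, \emph{The terminal leave in random greedy hypergraph
matching}, arXiv:2610.20414.

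\bibitem{KS} S.~Khoury and A.~Schild, \emph{No truly sublogarithmic-round algorithm
for distributed MIS in the LOCAL model}, arXiv:2610.18215.

\bibitem{LN} R.~Lyons and F.~Nazarov, \emph{Perfect matchings as IID factors on
non-amenable groups}, European J. Combin. 32 (2011), 1115--1125.

\bibitem{MMR} O.~C.~Martin, M.~M\'ezard and O.~Rivoire, \emph{Random multi-index
matching problems}, J. Stat. Mech. (2005), P09006.

\bibitem{RV} M.~Rahman and B.~Vir\'ag, \emph{Local algorithms for independent sets
are half-optimal}, Ann. Probab. 45 (2017), 1543--1577.

\bibitem{Rodl} V.~R\"odl, \emph{On a packing and covering problem}, European J.
Combin. 6 (1985), 69--78.

\bibitem{Tho} R.~Thornton, \emph{Limits of sparse hypergraphs}, arXiv:2410.17483.

\bibitem{Wein} A.~S.~Wein, \emph{Optimal low-degree hardness of maximum independent
set}, Math. Stat. Learn. 4 (2021), 221--251.

\end{thebibliography}

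\end{document}
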